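# Compact homogeneous S-spaces: group structures and an example without convergent sequences

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

All spaces are Hausdorff. An *S-space* is a regular hereditarily separable (HS) space that is not hereditarily Lindelöf. It is *strong* if all its finite powers are S-spaces. A *right topological group* is a group with a topology in which all right translations are continuous. Its underlying space is homogeneous.

**Known results.** De la Vega and Kunen [4] proved that CH gives a zero-dimensional, first countable, compact homogeneous strong S-space. They asked whether a compact S-space can be a right topological group. Without homogeneity, Todorčević [14] obtained compact strong S-spaces from the weaker hypothesis $\mathfrak b=\aleph_1$.

First countability in [4] is unavoidable under CH. Indeed, every countably tight homogeneous compactum is first countable if $2^{\aleph_0}<2^{\aleph_1}$ (de la Vega [3]) or if PFA holds (Dow [5]). Arhangel'skii asked whether this holds in ZFC. An older problem of W. Rudin asks whether every infinite homogeneous compactum contains a nontrivial convergent sequence. See [1, 12] for these problems.

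The closest examples I know are the following.

- Under $\diamondsuit$, Fedorchuk [7] built a compact S-space without nontrivial convergent sequences. De la Vega [2] built one whose nonempty clopen subsets are all homeomorphic. By the results above, neither is homogeneous.
- Van Mill [11] built a compactum of countable $\pi$-weight and uncountable character that is homogeneous under MA+¬CH. It has uncountable tightness.

**New results.** The first theorem weakens the hypothesis of [4], strengthens its conclusion, and answers its closing question.

**Theorem A.** *If $\mathfrak b=\aleph_1$, there is a zero-dimensional, first countable, compact right topological group that is a strong S-space.*

It follows from a general ZFC result.

**Theorem B.** *If $H$ is a nonempty zero-dimensional, first countable, homogeneous space with $|H|\le\mathfrak c$, then $H\times2^\omega$ admits the structure of a right topological group.*

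The third theorem removes first countability.

**Theorem C.** *If ZFC is consistent, so is ZFC together with the following statement: there is a zero-dimensional compact homogeneous S-space of character $\aleph_1$ with no nontrivial convergent sequences.*

Thus Arhangel'skii's question is independent of ZFC, even for HS spaces, and Rudin's question consistently has a negative answer. I know of no earlier consistent counterexample to either. The space in Theorem C is not claimed to be a *strong* S-space.

The proofs draw on Kunen's method of building freely acting groups [10], on Fedorchuk's resolutions [7], and on Koszmider's tree-indexed Boolean algebras [9]. Forcing isomorphisms by finite approximations goes back to Baumgartner. Lemma 5.1 is a form of Mitchell's strong properness. For forcing background, see [8].

## 2. Right topological groups

**Proof of Theorem B.** Free groups are residually finite. So for each $n\ge1$ there is a finite group $K_n$ with elements $k_s$ ($s\in2^n$) satisfying no nonempty reduced relation of length at most $n$. Put
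$$K=\prod_nK_n\cong2^\omega,\qquad \bar K=K\Big/\bigoplus_nK_n,\qquad a_r=(k_{r|n})_n\quad(r\in2^\omega).$$
The images $\bar a_r$ freely generate a subgroup $\mathbb F$ of $\bar K$. Let $T=H\times K$, and let $\nu:T\to\bar K$ be the natural map.

*Claim. For all $p,q\in T$ and $r\in2^\omega$ there is a homeomorphism $h$ of $T$ with $h(p)=q$ and $\nu(h(t))=\bar a_r\nu(t)$ for all $t\ne p$.*

Write $p=(x,k)$ and $q=(x',k')$, and put $b=a_r^{-1}k'k^{-1}$. Fix a decreasing clopen base $(U_n)$ at $x$. Define $f(z,m)=(z,m')$ by
$$m'_n=\begin{cases}b_nm_n&\text{if }z\in U_n\text{ and }m_i=k_i\text{ for all }i<n,\\ m_n&\text{otherwise.}\end{cases}$$
Each $m_n$ can be recovered continuously from $z,m'_1,\dots,m'_n$, so $f$ is a homeomorphism. It changes only finitely many coordinates of each point other than $p$. Follow $f$ by $(z,m)\mapsto(g(z),a_rm)$, where $g$ is a homeomorphism of $H$ taking $x$ to $x'$. This proves the claim.

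Fix $p\in T$ and enumerate $T=\{q_\alpha:\alpha<\mathfrak c\}$. We choose homeomorphisms $h_\alpha$ for some of the $\alpha$. Each contributes edges $t\to h_\alpha(t)$, labelled $\alpha$, to a graph on $T$. We keep this graph free of undirected cycles, including loops and multiple edges.

If $q_\alpha$ is already connected to $p$, do nothing. Otherwise let $A\le\bar K$ be generated by $\nu(p)$, the $\nu(q_\beta)$ for $\beta\le\alpha$, and the $\bar a_r$ used so far. Since $|A|<\mathfrak c$, some $\bar a_r$ occurs in the reduced form of no element of $A\cap\mathbb F$. Obtain $h_\alpha$ from the claim for $p,q_\alpha,r$.

Call the edges $p\to h_\beta(p)$ *exceptional* and all other edges *ordinary*. Suppose a cycle has appeared. It contains an ordinary edge labelled $\alpha$, since $p$ and $q_\alpha$ were not connected before. Take the maximal segment of ordinary edges containing this edge, or the whole cycle if it has no exceptional edge.

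Every vertex has exactly one incoming and one outgoing edge with each label. So the segment spells a reduced element $w\in\mathbb F$ involving $\bar a_r$. Its endpoints $t,t'$ satisfy $w=\nu(t')\nu(t)^{-1}$. They either coincide or both lie on exceptional edges. Hence $w\in A$, a contradiction.

The final graph is a tree, so the $h_\alpha$ generate a group acting freely and transitively on $T$. Let $g_t$ be its unique element taking $p$ to $t$. Then $s\cdot t=g_t(s)$ is a group operation with continuous right translations. ∎

**Proof of Theorem A.** We use three published results.

1. If $\mathfrak b=\aleph_1$, some uncountable subset of $2^\omega$ has a finer, locally compact, locally countable topology with all finite powers HS [14, Chapter 2]. Under CH one can use the construction in [4, Theorem 2.4].
2. Any such space $Y$ embeds in a zero-dimensional first countable compactum $Z=Y\mathbin{\dot\cup}2^\omega$ with $Z^\omega$ HS [4, Lemmas 2.2 and 3.2].
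3. If $Z$ is zero-dimensional and first countable, then $Z^\omega$ is homogeneous [6].

By Theorem B, $Z^\omega\times2^\omega$ is a right topological group. It is HS, being the product of an HS space and a second countable space. It is homeomorphic to each of its finite powers, and it contains the non-Lindelöf space $Y$. ∎

Theorem B also answers Reznichenko's question [13] whether van Mill's space $2^\omega\times\mathbf T$ is a right topological group. Here $\mathbf T$ is van Douwen's homogeneous zero-dimensional separable metrizable space. It is not itself a right topological group [13], so the factor $2^\omega$ in Theorem B is needed.

The rest of the paper proves Theorem C.

## 3. A family of compact spaces

This section is in ZFC. We topologize a set of branches $L^{\omega_1}$ so that the complement of each branch $y$ is described by a scattered space $Y_y$. Later we force these scattered spaces to be isomorphic.

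### The alphabet

Let $\Lambda$ be the free group on two generators, $\partial\Lambda$ its boundary, and $\widehat\Lambda$ its profinite completion. The diagonal action of $\Lambda$ on the Cantor set $L=\partial\Lambda\times\widehat\Lambda$ is free. A *$\Lambda$-embedding* is an injection $L\to L$ that agrees with an element of $\Lambda$ on each cell of some finite clopen partition.

**Lemma 3.1.**

(a) *Every nonempty open subset of $L$ contains the range of a $\Lambda$-embedding. In particular, all orbits are dense.*

(b) *For every $l\in L$, the set $L\setminus\{l\}$ is the disjoint union of the ranges of $\Lambda$-embeddings $\theta_n$, $n<\omega$.*

*Proof.* (a) Consider a nonempty open set $U\times gN$, with $N$ an open normal subgroup of $\widehat\Lambda$. Let $C\subsetneq\partial\Lambda$ be clopen and let $g'N$ be any coset. Choose $\lambda\in\Lambda$ with $\lambda g'N=gN$. Choose $w\in\Lambda$ with attracting fixed point in $U$ and repelling fixed point outside $\lambda C$. For a suitable large $n$ we have $w^n\in N$, and $w^n\lambda$ maps $C\times g'N$ into $U\times gN$. Now partition $L$ into finitely many sets $C\times g'N$, and use disjoint open subsets of $U$ for them.

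(b) By (a), a compact open subset of either $\omega\times L$ or $L\setminus\{l\}$ can be moved piecewise by $\Lambda$ into the complement of any compact subset of the other. Go back and forth. ∎

Fix $l_0\in L$.

### Scattered spaces and admissible maps

For $\xi<\omega_1$, let $S_\xi$ consist of the finite sequences
$$\langle(\xi_1,\lambda_1),\dots,(\xi_k,\lambda_k)\rangle,\qquad \xi>\xi_1>\dots>\xi_k,\quad\lambda_i\in\Lambda.$$
Such a sequence has *rank* $\xi_k$, and the empty sequence has rank $\xi$. The set $Z_\xi=S_\xi\setminus\{\emptyset\}$ is a disjoint union of copies of $S_\rho$, indexed by the first entries $(\rho,\lambda)\in\xi\times\Lambda$. Recursively give $Z_\xi$ the sum topology, and let $S_\xi$ be its one-point compactification. Write $Z_\eta^{<\xi}$ for the open set of points of $Z_\eta$ of rank below $\xi$.

A rank-preserving injection $f$ with open domain is *admissible* if, for each $a\in\operatorname{dom}f$,
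$$f(a^\frown a')=f(a)^\frown a'\quad\text{for all $a'$ in a neighbourhood of $\emptyset$ in }S_{\operatorname{rk}a}.$$
Admissible maps are open embeddings. They are closed under composition and inversion. The notion is local, so it also applies to sums of these spaces and to direct limits along admissible maps.

A *piece* is an admissible map with compact domain. It is *below* $\rho$ if all ranks in its domain are less than $\rho$. The ranks in a nonempty compact set have a maximum. Pieces from $Z_\xi$ to $Z_\eta$ have finite descriptions, so there are countably many of them and forcing adds no new ones.

One of these spaces has *type* $\eta$ if all its ranks are below $\eta$ and the complement of each compact set contains an admissible copy of every $S_\rho$, $\rho<\eta$. For example, $Z_\eta$ has type $\eta$. A piece between two spaces of the same type can be extended to include any given point in its domain or range. Hence any two countable spaces of the same type are related by an admissible bijection.

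The *$\lambda$-sheet* of $Z_\xi$ consists of the sequences with $\lambda_1=\lambda$. A compact set meets only finitely many sheets. Let $\Lambda$ act on $Z_\xi$ by left multiplication on $\lambda_1$. Let $e_\xi:Z_\xi\to L$ be the equivariant map with value $\lambda l_0$ on the $\lambda$-sheet.

A $\Lambda$-embedding $\theta$ induces an admissible bijection $\hat\theta:Z_\xi\to e_\xi^{-1}[\theta L]$, given by
$$\hat\theta(a)=\lambda a\quad\text{when}\quad\theta(e_\xi a)=\lambda e_\xi a .$$
Put $R_l=e_\xi^{-1}(l)\subseteq Z_\xi$. This set is empty or a single sheet.

### Systems

A *word* is a function $u:[\xi,\eta)\to L$, where $\xi\le\eta<\omega_1$. A *branch* is an element of $L^{\omega_1}$. We write $u[\rho,\delta)$ for the restriction of $u$ to an interval, and $u|\delta$ for its restriction below $\delta$.

A *chart* for a letter $l$ at position $\xi$ consists of a sequence $(\theta_n)$ as in Lemma 3.1(b) and an admissible bijection
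$$\chi:(\omega\times S_\xi)\oplus R_l\longrightarrow Z_{\xi+1}.$$
Both sides have type $\xi+1$, so charts exist. A chart *induces* the admissible bijection $\iota:Z_\xi\to Z_{\xi+1}^{<\xi}$ given by
$$\iota(\hat\theta_na)=\chi(n,a),\qquad \iota|R_l=\chi|R_l.$$
Its *$\lambda$-translate* is the chart for $\lambda l$ that uses $(\lambda\theta_n)$, the same $\chi$ on $\omega\times S_\xi$, and $\chi\lambda^{-1}$ on $R_{\lambda l}$. The translate induces $\iota\lambda^{-1}$.

A *system* assigns to each word $u$ on $[\xi,\eta)$ an admissible bijection $\iota_u:Z_\xi\to Z_\eta^{<\xi}$, subject to two conditions.

- Empty words give identity maps, and $\iota_{u^\frown v}=\iota_v\iota_u$.
- The maps for one-letter words are induced by specified charts. At each position, the chart of $\lambda l$ is the $\lambda$-translate of the chart of $l$.

Suppose $y:[0,\eta)\to L$, where $\eta\le\omega_1$ is a limit. Let $Y_y$ be the direct limit of the $Z_\rho$, $\rho<\eta$, along the maps $\iota_{y[\rho,\rho')}$. It has type $\eta$. Write $j^y_\rho:Z_\rho\to Y_y$ for the canonical embedding onto the points of rank below $\rho$.

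### The space of a system

Fix a system and put
$$K_\xi=\{(a,z):a\in S_\xi,\ z\in L^{[\operatorname{rk}a,\,\omega_1)}\}.$$
Identify $(\emptyset,z)$ with $z$, and call such points *top points*. Our space will be
$$X=K_0=L^{\omega_1}.$$

For a word $u$ starting at $\xi$, the *cone* $[u]\subseteq K_\xi$ is the set of top points extending $u$. For $A\subseteq S_\xi$, let $\tilde A$ be its preimage in $K_\xi$. An admissible map $f$ lifts to $\tilde f(a,z)=(f(a),z)$.

Lift $e_\xi$ and the action of $\Lambda$ to $\tilde Z_\xi$. On top points put $e_\xi(z)=z(\xi)$, and let $\Lambda$ act on the coordinate $z(\xi)$ alone. The formula for $\hat\theta$ now defines a bijection $K_\xi\to e_\xi^{-1}[\theta L]$.

For each word $u$ on $[\xi,\eta)$ we define a bijection $\Phi_u:K_\eta\to K_\xi$, by recursion on $\eta$. On top points, $\Phi_u(z)=u^\frown z$. Empty words give identities. For a single letter $l$ with chart $((\theta_n),\chi)$, put
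$$\Phi_l(\chi(n,a),z)=\hat\theta_n(a,z)\quad(a\in S_\xi),\qquad \Phi_l(\chi(a),z)=(a,z)\quad(a\in R_l).$$
This is a bijection because $[l]$, $\tilde R_l$ and the sets $\hat\theta_n[K_\xi]$ partition $K_\xi$. Put $\Phi_{u^\frown l}=\Phi_u\Phi_l$. For limit $\eta$, put
$$\Phi_u=\Phi_{u|\rho}\,\tilde\iota_{u[\rho,\eta)}^{\,-1}\quad\text{over }Z_\eta^{<\rho}\qquad(\xi\le\rho<\eta).$$
By induction, these partial maps cohere and have ranges $K_\xi\setminus[u|\rho]$, and
$$\Phi_{u^\frown v}=\Phi_u\Phi_v,\qquad \Phi_u\tilde\iota_u=\mathrm{id}_{\tilde Z_\xi},\qquad\Phi_{\lambda l}=\lambda\Phi_l.\tag{1}$$

The *basic neighbourhoods* of a top point $z\in K_\xi$ are the sets
$$K_\xi\setminus\Phi_{z|\eta}[\tilde A]\qquad(\xi\le\eta<\omega_1,\ A\subseteq Z_\eta\text{ compact open}).$$
By (1), any such set can be rewritten with any larger $\eta$, so these sets form a filter base. The basic neighbourhoods of a general point $(a,z)$ are the images of those of $z\in K_{\operatorname{rk}a}$ under the prefix map $(a',z')\mapsto(a^\frown a',z')$.

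**Proposition 3.2.**

(a) *These neighbourhoods define a compact zero-dimensional Hausdorff topology on each $K_\xi$. The maps $\Phi_u$ are homeomorphisms, and lifts of admissible maps are open embeddings.*

(b) *Every point of $X$ has character $\aleph_1$.*

(c) *Every open subset of $K_\xi$ containing a top point contains $e_\xi^{-1}[O]$ for some nonempty clopen $O\subseteq L$.*

(d) *Suppose branches $y,y'$ agree on a final segment, or there is an admissible bijection $Y_y\to Y_{y'}$. Then some homeomorphism of $X$ takes $y$ to $y'$ and takes $[y|\rho]$ onto $[y'|\rho]$ for all large $\rho$.*

*Proof.* (a) Call an injection *regular* if, at each point of its domain, it carries a base of the neighbourhood filter to a base of the neighbourhood filter of the image point.

If $U\subseteq S_\xi$ is open, then $\tilde U$ contains a basic neighbourhood of each of its points. Prefix maps are regular by definition. Hence lifts of admissible maps are regular. Each $\lambda\in\Lambda$ is therefore regular at non-top points, and it is regular at top points by (1).

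The map $e_\xi$ is locally constant at non-top points. At a top point $z$, the chart of $z(\xi)$ gives the basic neighbourhoods $e_\xi^{-1}[L\setminus\bigcup_{n<m}\theta_nL]$, $m<\omega$. So $e_\xi$ is continuous with respect to the neighbourhood filters. Thus each $\hat\theta$ agrees locally with elements of $\Lambda$, and is regular.

It follows by induction from its definition that $\Phi_u$ is regular at non-top points. It is regular at top points by (1). Consequently every basic neighbourhood, and also its complement, contains a basic neighbourhood of each of its points. So we have a topology with a clopen base. It is Hausdorff because the basic neighbourhoods of a point intersect in that point.

For compactness, let $\mathcal U$ be an ultrafilter on $K_\xi$. Its projection converges to some $a\in S_\xi$. Passing to the copy of $K_{\operatorname{rk}a}$ at $a$, we may assume $a=\emptyset$. We construct $z$ recursively so that no set $\Phi_{z|\eta}[\tilde A]$, with $A\subseteq Z_\eta$ compact, belongs to $\mathcal U$.

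This holds for $\eta=\xi$, and it persists at limits by (1). Given $z|\eta$, let $l=z(\eta)$ be the limit of $e_\eta\Phi_{z|\eta}^{-1}$ along $\mathcal U$. For compact $A\subseteq Z_{\eta+1}$, the set $\Phi_l[\tilde A]$ is covered by finitely many sets $e_\eta^{-1}[\theta_nL]$ and the lift of a compact subset of $R_l$. None of these belongs to $\Phi_{z|\eta}^{-1}\mathcal U$. So the recursion continues, and $\mathcal U$ converges to $z$.

(b) A branch $z$ has at most $\aleph_1$ basic neighbourhoods. Any countably many of them contain a common cone $[z|\eta]$.

(c) Consider $N=K_\xi\setminus\Phi_{l^\frown v}[\tilde A]$, where $l^\frown v$ is a word on $[\xi,\eta)$. The open set $B=\iota_v^{-1}[Z_\eta\setminus A]\subseteq Z_{\xi+1}$ contains a point of rank $\xi$. This point is $\chi(n,\emptyset)$ for some $n$, where $((\theta_n),\chi)$ is the chart of $l$. Thus
$$N\supseteq\Phi_l[\tilde B]\supseteq\hat\theta_n[K_\xi\setminus\tilde C]$$
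for some compact $C\subseteq Z_\xi$. Choose a nonempty clopen $O'$ missing the finite set $e_\xi[C]$, and put $O=\theta_n[O']$.

(d) In the first case use $\Phi_{y'|\rho}\Phi_{y|\rho}^{-1}$ for a large $\rho$. In the second, let $h$ be the bijection and put $g_\rho=(j_\rho^{y'})^{-1}hj^y_\rho$. By (1), the homeomorphisms
$$\Phi_{y'|\rho}\,\tilde g_\rho\,\Phi_{y|\rho}^{-1}:X\setminus[y|\rho]\longrightarrow X\setminus[y'|\rho]$$
between open sets cohere. Their union is a homeomorphism $X\setminus\{y\}\to X\setminus\{y'\}$, which extends to the one-point compactifications. ∎

For a word $u$ on $[\xi,\eta)$ and $k\in K_\xi\setminus[u]$, let $\operatorname{pos}_u(k)\in Z_\eta$ be the first coordinate of $\Phi_u^{-1}(k)$. By (1),
$$\operatorname{pos}_{u^\frown v}(k)=\iota_v(\operatorname{pos}_u(k)).\tag{2}$$
If a top point $z$ first differs from $u$ at $\mu$, and $((\theta_n),\chi)$ is the chart of $u(\mu)$, then
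$$\operatorname{pos}_{u|(\mu+1)}(z)=\chi(n,\emptyset),\quad\text{where }z(\mu)\in\theta_nL.\tag{3}$$
This point has rank $\mu$.

## 4. The forcing

Start with a model $V$ of GCH, and take $l_0\in V$. The Cantor set $L$, its clopen sets and its $\Lambda$-embeddings are reinterpreted in extensions as usual. Let $x$ be the constant branch with value $l_0$.

Two nonempty words ending at the same ordinal $\eta$ have the same *class* in either of these cases:

- $\eta$ is a limit and the words agree on a nonempty final segment;
- $\eta$ is a successor and their last letters lie in the same $\Lambda$-orbit.

We build a system by a finite support iteration $\langle P_\gamma:\gamma\le\omega_2\rangle$, *treating* one class at a time. A word or branch is *covered before $\gamma$* if the classes of all its nonempty countable initial segments are treated before stage $\gamma$. The map $\iota_u$ will be defined as soon as $u$ is covered. There are two kinds of stages.

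**Cohen stages.** We are given $0<\eta_\gamma<\omega_1$ and a $P_\gamma$-name for a word $u_\gamma$ on $[0,\eta_\gamma)$. Force with the countable set of pieces from $Z_{\eta_\gamma}$ to itself, ordered by extension. This adds an admissible permutation $c_\gamma$ of $Z_{\eta_\gamma}$.

The stage is *active* if all proper initial segments of $u_\gamma$ are covered and its class is untreated. In that case it treats this class, as follows.

- Suppose $\eta_\gamma$ is a limit. Choose in $V[G_\gamma]$ an admissible bijection $\psi:Y_{u_\gamma}\to Z_{\eta_\gamma}$. Put $\psi_{\gamma,\rho}=\psi j_\rho^{u_\gamma}$ for $\rho<\eta_\gamma$.
- Suppose $\eta_\gamma=\rho+1$. Choose in $V[G_\gamma]$ a chart $((\theta_n),\chi)$ for $l=u_\gamma(\rho)$ with $\chi\in V$. This is possible because $R_l\in V$. Let $\psi_{\gamma,\rho}$ be the induced map. Assign the chart $((\theta_n),c_\gamma\chi)$ to $l$, and its translates to the rest of the orbit.

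In both cases put
$$\iota_{u_\gamma[\rho,\eta_\gamma)}=g_{\gamma,\rho}:=c_\gamma\psi_{\gamma,\rho}.$$

By induction on its endpoint, every covered word $u$ is a finite concatenation of words $u_\gamma[\rho,\eta_\gamma)$ with $\eta_\gamma$ a limit, and letters $\lambda u_\gamma(\rho)$ with $\eta_\gamma=\rho+1$. Here all the stages $\gamma$ are active. Call the finite list of these parameters a *code* for $u$. Define $\iota_u$ as the corresponding composition of maps $g_{\gamma,\rho}$ and $g_{\gamma,\rho}\lambda^{-1}$. For limit $\eta_\gamma$ we have
$$g_{\gamma,\rho}=g_{\gamma,\rho'}\,\iota_{u_\gamma[\rho,\rho')}\qquad(\rho\le\rho'<\eta_\gamma).\tag{4}$$
By (4) and induction on the endpoint, $\iota_u$ is independent of the code, and the system axioms hold for covered words. If $u$ is covered before $\gamma$, then $u,\iota_u\in V[G_\gamma]$.

Stage $0$ is trivial. For $0<\gamma<\omega_1$, stage $\gamma$ is the Cohen stage with $u_\gamma=x|\gamma$.

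**Branch stages.** We are given a $P_\beta$-name for a branch $y_\beta$, where $\beta\ge\omega_1$. The stage is *active* if $y_\beta$ is covered before $\beta$ and differs at unboundedly many positions from $x$ and from the branch of each earlier active branch stage.

If the stage is inactive, force trivially. If it is active, force with the pieces from $Y_x$ to $Y_{y_\beta}$. Both spaces have type $\omega_1$, so this adds an admissible bijection $h_\beta:Y_x\to Y_{y_\beta}$. Put $g_{\beta,\rho}=(j^{y_\beta}_\rho)^{-1}h_\beta j^x_\rho$. Then
$$g_{\beta,\rho}=\iota_{y_\beta[\rho,\rho')}^{-1}\,g_{\beta,\rho'}\,\iota_{x[\rho,\rho')}\qquad(\rho\le\rho').\tag{5}$$

**Traces.** The *$\rho$-trace* of a condition $p$ in an active iterand is $p\psi_{\gamma,\rho}$ at a Cohen stage $\gamma$, and $(j^{y_\beta}_\rho)^{-1}pj_\rho^x$ at a branch stage $\beta$. Thus $g_{\nu,\rho}$ is the union of the $\rho$-traces of the conditions in the generic filter at stage $\nu$. We need two facts.

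**(T1)** If $p$ is below $\rho$, its $\rho$-trace is a piece, so it lies in $V$. At a Cohen stage with $\eta_\gamma=\rho+1$, the $\rho$-trace of *every* $p$ lies in $V$. Indeed, it is determined by $p$, $\chi$ and finitely many $\theta_n$.

**(T2)** Suppose $f$ is a piece between the same spaces as the $\rho$-trace of $p$, and its union with that trace is an injective function. Then $p$ has an extension $p+f$ whose $\rho$-trace is this union. It is $p\cup f\psi_{\gamma,\rho}^{-1}$ or $p\cup j^{y_\beta}_\rho f(j_\rho^x)^{-1}$, respectively.

Coordinates of conditions in the iteration are names. We often use the following observation: if $q$ forces an absolute statement about objects with $P_\nu$-names, then $q|\nu$ already forces it.

## 5. Reduction to countable models

Let $P=P_\kappa$, with $\omega_1\le\kappa\le\omega_2$, be any iteration of the above form. Assume that $P_\beta$ is ccc for all $\beta<\kappa$. Let $M$ be a countable elementary submodel of a large $H(\Theta)$ containing the iteration and its defining data. Put $\zeta=M\cap\omega_1$.

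For $\beta\in M\cap\kappa$, the model $M[G_\beta]$ is elementary and meets $\omega_1$ in $\zeta$. So $x$ and the branches $y_\beta$ of the active branch stages in $M$ differ pairwise at unboundedly many positions below $\zeta$. Hence:

$(*)$ *The restrictions of these branches to $\zeta$ have pairwise distinct classes.*

Call a Cohen stage $\gamma$ *free below $q_0$* if $\gamma\notin M$, $\eta_\gamma\le\zeta$, and $q_0$ forces that $\gamma$ does not treat the class of $y_\beta|\zeta$ for any active branch stage $\beta\in M$. By $(*)$, stage $\zeta$ is free below every condition.

**Lemma 5.1.** *Let $\gamma$ be free below $q_0$. For each piece $\sigma$ in the iterand at $\gamma$, let $D_\sigma\subseteq P_\gamma$ be dense open below $q_0|\gamma$. Then there are $q\le q_0$ and $\bar q\in P\cap M$ such that:*

(i) *$q(\gamma)=\check\sigma$ for some $\sigma$, and $q|\gamma\in D_\sigma$;*

(ii) *every $r\le\bar q$ in $M$ is compatible with every $q^+\le q$ that differs from $q$ only at $\gamma$.*

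*Proof.* The idea is to satisfy a demand of $r$ on $h_\beta$ by adjusting the Cohen generic attached to $y_\beta|\zeta$. Call a Cohen stage $\nu$ *high* if $\eta_\nu>\zeta$. No Cohen stage with $\eta_\nu\ge\zeta$ belongs to $M$.

**Step 1: preparation.** Starting with $q=q_0$, we handle a decreasing sequence of stages. Handling $\nu$ strengthens only $q|\nu$, apart from replacing $q(\nu)$ by a name forced to equal it. It may also *mark* finitely many stages below $\nu$.

The next stage handled is the largest one, below all those already handled, that is marked, equals $\gamma$, or lies in $\operatorname{supp}(q)\cap M$. There are four cases.

1. *The stage $\nu$ is a Cohen stage in $M$, or $\nu=\gamma$.* Decide $q(\nu)$ and replace it by a check name. If $\nu=\gamma$, also arrange (i).

2. *The stage is a branch stage $\beta\in M$.* Decide whether it is active. If it is not, remove it from the support. If it is, put $\beta$ into a set $B$. Decide an ordinal $\xi_\beta\ge\zeta$ such that $q(\beta)$ is below $\xi_\beta$, and decide its $\xi_\beta$-trace.

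   Decide codes for $x[\zeta,\xi_\beta)$ and $y_\beta[\zeta,\xi_\beta)$. By (5), they express $g_{\beta,\zeta}$ as a specific finite composition $W_\beta$. Its factors are $g_{\beta,\xi_\beta}$, elements of $\Lambda$, and maps $g_{\mu,\rho}^{\pm1}$ with $\mu<\beta$ high and $\rho\ge\zeta$. Mark these $\mu$.

   Also decide and mark the stage $\epsilon_\beta<\beta$ that treats the class of $y_\beta|\zeta$. Decide $\rho_\beta<\zeta$ such that $y_\beta$ and $u_{\epsilon_\beta}$ agree on $[\rho_\beta,\zeta)$.

3. *The stage $\nu$ is marked and high.* Decide $q(\nu)$. If $\eta_\nu$ is a successor, let $\xi_\nu$ be its predecessor. Otherwise choose $\xi_\nu<\eta_\nu$ such that $q(\nu)$ is below $\xi_\nu$, and $\xi_\nu\ge\rho$ whenever $g_{\nu,\rho}^{\pm1}$ occurs in some $W_\beta$. Decide the $\xi_\nu$-trace of $q(\nu)$, using (T1).

   Decide codes for the relevant words $u_\nu[\rho,\xi_\nu)$. Use (4) to rewrite each occurrence of $g_{\nu,\rho}$ in terms of $g_{\nu,\xi_\nu}$, elements of $\Lambda$, and maps $g_{\mu,\rho'}$ with $\mu<\nu$ high and $\rho'\ge\zeta$. Mark these $\mu$.

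4. *The stage is $\epsilon_\beta$.* Decide $q(\epsilon_\beta)$, and increase $\rho_\beta<\zeta$ so that this piece is below $\rho_\beta$. Decide its $\rho_\beta$-trace $s_\beta$.

By $(*)$ and freeness, the $\epsilon_\beta$ are distinct and differ from $\gamma$ and $\zeta$. Thus the cases do not overlap. The process ends after finitely many rounds because the stages decrease.

Let $F$ consist of $B$ and the marked high stages. The members of $F$ and the $\epsilon_\beta$ all exceed $\zeta$. Neither $\gamma$ nor any $\epsilon_\beta$ belongs to $F$. Each $W_\beta$ now involves only elements of $\Lambda$ and maps $g_{\nu,\xi_\nu}^{\pm1}$ with $\nu\in F$. Moreover, $q$ forces $g_{\beta,\zeta}=W_\beta$.

**Step 2: deciding $g_{\beta,\zeta}$ by changing only $F$.** Call $q'\le q$ *determined* if, for each $\nu\in F$, the condition $q'|\nu$ forces the $\xi_\nu$-trace of $q'(\nu)$ to equal a specific element of $V$. The condition $q$ is determined.

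**(D)** *Let $q'$ be determined, let $\beta\in B$, and let $A\subseteq Z_\zeta$ be compact open. There are a determined $q''\le q'$, differing from $q'$ only on $F$, and a piece $t$ with domain $A$, such that $q''\Vdash t\subseteq g_{\beta,\zeta}$. The same holds with range $A$ in place of domain $A$.*

Indeed, evaluating $W_\beta$ or its inverse on $A$ passes through finitely many compact open sets. So it uses only a piece $f_\nu$ of each $g_{\nu,\xi_\nu}$. Take an auxiliary extension of $q'$ deciding these pieces. The union of $f_\nu$ with the decided trace of $q'(\nu)$ is then an injective function. This is a fact about two objects of $V$.

Now discard the auxiliary extension. By (T2), we can put $q''(\nu)=q'(\nu)+f_\nu$ for $\nu\in F$ and leave the other coordinates unchanged. This condition is determined and forces the same evaluation, proving (D).

**Step 3: definition of $\bar q$.** For each $\beta\in B$, use (D) to strengthen $q$ so that it decides a piece
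$$\bar t_\beta\subseteq g_{\beta,\zeta}\quad\text{with}\quad\operatorname{ran}\bar t_\beta=\operatorname{ran}s_\beta.$$
This piece is below $\rho_\beta$. Next strengthen $q|(\zeta+1)$ to decide pieces
$$\bar k_\beta\subseteq\iota_{x[\rho_\beta,\zeta)}\quad\text{with}\quad\operatorname{ran}\bar k_\beta=\operatorname{dom}\bar t_\beta.$$
If $\gamma=\zeta$, arrange (i) again. Finally, strengthen $q|\zeta$ so that all its coordinates are check names. This is the final $q$. It is determined and satisfies (i).

Put $\bar\pi_\beta=s_\beta^{-1}\bar t_\beta\bar k_\beta$. This is a piece from $Z_{\rho_\beta}$ to itself with range $\operatorname{dom}s_\beta$. It belongs to $M$, since $\rho_\beta<\zeta$.

Let $\bar q$ agree with $q$ at the Cohen stages in $M$. For $\beta\in B$, let $\bar q(\beta)$ name $j^{y_\beta}_{\rho_\beta}\bar\pi_\beta(j^x_{\rho_\beta})^{-1}$ if $\beta$ is active, and the trivial condition otherwise. All other coordinates of $\bar q$ are trivial. Then $\bar q\in P\cap M$.

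**Step 4: amalgamation.** Let $r$ and $q^+$ be as in (ii). Strengthen $r$ within $M$, working downwards through $B$. We obtain ordinals $\rho'_\beta\in[\rho_\beta,\zeta)$ and pieces $\pi_\beta$ such that $r|\beta$ forces: if $\beta$ is active, then $r(\beta)$ is below $\rho'_\beta$ and has $\rho'_\beta$-trace $\pi_\beta$.

We have $r|\zeta\le q^+|\zeta$ and $\operatorname{supp}(r)\subseteq M$. Strengthen $q^+|(\zeta+1)$ to lie below $r|(\zeta+1)$ and to decide pieces
$$k_\beta\subseteq\iota_{x[\rho'_\beta,\zeta)}\quad\text{with}\quad\operatorname{dom}k_\beta=\operatorname{dom}\pi_\beta.$$
Then use (D) to decide pieces $t_\beta\subseteq g_{\beta,\zeta}$ with domain $\operatorname{ran}k_\beta$. Call the resulting condition $q'$. Its coordinates $\epsilon_\beta$ are still those of $q$. The pieces $t_\beta$ and $\bar t_\beta$ agree on their common domain.

We build a common extension of $q'$ and $r$ by going upwards through their finite supports. At a stage outside $M$, use $q'$. At a stage in $M\setminus B$, one of the two coordinates extends the other, so use the stronger. On reaching $\beta\in B$, we will go back and strengthen coordinate $\epsilon_\beta$. Since the $\epsilon_\beta$ are distinct, that coordinate has not been changed before.

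So let $\beta\in B$, and let $p\le q'|\beta,\ r|\beta$ be the condition built so far. Drop the subscript $\beta$ from $y,\epsilon,\rho,\rho'$ and the pieces, and put
$$f=t\,k\,\pi^{-1}.$$
This is a piece from $Z_{\rho'}$ to $Z_\zeta$. Since $r\le\bar q$, the condition $p$ forces, for all $a\in\operatorname{dom}\bar\pi$,
$$\pi\,\iota_{x[\rho,\rho')}(a)=\iota_{y[\rho,\rho')}\,\bar\pi(a).$$
It therefore forces
$$f\,\iota_{y[\rho,\rho')}\,\bar\pi(a)=t\,k\,\iota_{x[\rho,\rho')}(a)=\bar t\,\bar k(a)=s\,\bar\pi(a).$$
Now $\operatorname{ran}\bar\pi=\operatorname{dom}s$, and $p$ forces that $y$ agrees with $u_\epsilon$ on $[\rho,\zeta)$. Hence
$$p\Vdash f\,\iota_{u_\epsilon[\rho,\rho')}\supseteq s.$$
This statement concerns $V[G_\epsilon]$, so $p|\epsilon$ forces it. Since $\psi_{\epsilon,\rho}=\psi_{\epsilon,\rho'}\iota_{u_\epsilon[\rho,\rho')}$, it implies
$$f\psi_{\epsilon,\rho'}^{-1}\supseteq s\psi_{\epsilon,\rho}^{-1}=p(\epsilon).$$
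Thus we may strengthen $p$ by replacing $p(\epsilon)$ with $f\psi_{\epsilon,\rho'}^{-1}$.

The strengthened $p$ forces $f\subseteq\iota_{y[\rho',\zeta)}$. Also $p^\frown q'(\beta)$ forces $t\subseteq g_{\beta,\zeta}$. By (5), it forces
$$g_{\beta,\rho'}\supseteq f^{-1}tk=\pi,$$
that is, $r(\beta)\subseteq h_\beta$. So $p$ forces that $q'(\beta)\cup r(\beta)$ is a piece. Use this union at coordinate $\beta$ and continue. This proves (ii). ∎

**Corollary 5.2.** *Every iteration of the above form is ccc.*

*Proof.* Induct on its length. Up to $\omega_1$, it is a finite support product of countable posets. For a longer iteration, let $A$ be a maximal antichain, and choose $M$ containing $A$. Given $q_0\in A$, apply Lemma 5.1 with $\gamma=\zeta$. By elementarity, some $r\le\bar q$ in $M$ extends a member of $A\cap M$. That member is compatible with $q_0$, so it equals $q_0$. Hence $A\subseteq M$. ∎

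## 6. Proof of Theorem C

Each iterand has size at most $\aleph_1$. By GCH and Corollary 5.2, the usual bookkeeping gives an iteration $P=P_{\omega_2}$ with the following property. Every word starting at $0$ in the final model is presented at cofinally many Cohen stages, and every branch is presented at cofinally many branch stages. The final model $V[G]$ satisfies $2^{\aleph_0}=2^{\aleph_1}=\aleph_2$.

By induction on its endpoint, every word in $V[G]$ is covered before some stage. So we have a system. Let $X$ be its space. It is compact and zero-dimensional, and every point has character $\aleph_1$. In particular, it is not hereditarily Lindelöf.

### Homogeneity

Every branch $y$ is covered before some stage below $\omega_2$, and is presented later. So $y$ agrees on a final segment with $x$ or with the branch of an active branch stage. By Proposition 3.2(d), some homeomorphism takes $x$ to $y$ and takes $[x|\rho]$ onto $[y|\rho]$ for all large $\rho$.

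### No convergent sequences

We use the following observation twice.

**(E)** *Let $\sigma$ be a piece from $Z_\delta$ to itself, let $d\in Z_\delta\setminus\operatorname{dom}\sigma$, and let $O\subseteq L$ be nonempty and clopen. Then some piece extending $\sigma$ maps $d$ into $e_\delta^{-1}[O]$.*

Indeed, $e_\delta^{-1}[O]$ contains infinitely many sheets. One of them misses $\operatorname{ran}\sigma$, and it contains a copy of $S_{\operatorname{rk}d}$.

**Lemma 6.1.** *If $T\subseteq X$ and $y\in\overline T\setminus T$, then the closure of some countable subset of $T$ contains a cone $[y|\xi]$.*

*Proof.* By the homeomorphisms above, we may assume $y=x$. Choose $M$ containing a name $\dot T$ for $T$. Let $q_0$ force $x\in\overline{\dot T}\setminus\dot T$, and let $O\subseteq L$ be nonempty and clopen. We find an extension of $q_0$ forcing
$$\dot T\cap M[\dot G]\cap\Phi_{x|\zeta}\big[e_\zeta^{-1}[O]\big]\ne\emptyset.\tag{6}$$
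By density and Proposition 3.2(c), this gives $[x|\zeta]\subseteq\overline{T\cap M[G]}$, as required.

Apply Lemma 5.1 with $\gamma=\zeta$. For each $\sigma$, choose $\rho<\zeta$ with $\sigma$ below $\rho$, and let $D_\sigma$ consist of the conditions deciding its $\rho$-trace. We obtain $q,\bar q,\sigma,\rho$ and a compact open set $A\subseteq Z_\rho$ such that $q$ forces $\operatorname{dom}\sigma=\psi_{\zeta,\rho}[A]$. Note that $A\in M$.

The clopen set $\Phi_{x|\rho}[\tilde A]$ misses $x$. So $q$ forces that some point of $\dot T$ lies outside it. Since $q$ and $\bar q$ are compatible, there are $r\le\bar q$, a name $\dot z$, a countable ordinal $\rho'\ge\rho$, and $a\in Z_{\rho'}$ such that
$$r\Vdash\dot z\in\dot T\setminus[x|\rho']\ \text{ and }\ \operatorname{pos}_{x|\rho'}(\dot z)=a\notin\iota_{x[\rho,\rho')}[A].$$
All parameters of this assertion lie in $M$. So we can choose $r,\dot z,\rho',a$ in $M$.

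Let $d=\psi_{\zeta,\rho'}(a)$, an object of $V[G_\zeta]$. Obtain $q^+$ from $q$ by putting at coordinate $\zeta$ a name for the following piece: an extension of $\sigma$ given by (E) if $d\notin\operatorname{dom}\sigma$, and $\sigma$ otherwise.

By Lemma 5.1, $q^+$ and $r$ have a common extension. It forces $d\notin\operatorname{dom}\sigma$. By (2), it therefore forces
$$\operatorname{pos}_{x|\zeta}(\dot z)=c_\zeta(d)\in e_\zeta^{-1}[O].$$
This gives (6). ∎

Cones are uncountable, while a convergent sequence has countable closure. So $X$ has no nontrivial convergent sequences.

### Hereditary separability

Suppose $X$ is not HS. Then there are points $z_\alpha$ and open sets $N_\alpha\ni z_\alpha$, for $\alpha<\omega_1$, such that
$$z_\alpha\notin N_{\alpha'}\quad\text{whenever }\alpha<\alpha'.$$
The closure of countably many $z_\alpha$ contains only countably many of them. By Lemma 6.1, every branch $y$ therefore has a cone $[y|\xi]$ containing only countably many $z_\alpha$.

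Choose $M$ containing names for these sequences. Since $P$ is ccc, $M[G]$ is elementary and has the same ordinals as $M$. For a branch $y\in M[G]$, the cone above can be chosen with $\xi<\zeta$. The indices of the $z_\alpha$ in it are then all below $\zeta$. Hence
$$z_\zeta|\zeta\ne y|\zeta\quad\text{for every branch }y\in M[G].\tag{7}$$

Note also that every code of a word in $M[G]$ belongs to $M$. Its cut points are below $\zeta$, and its stages are determined by initial segments of the word.

**Finding a free stage.** Let $t=z_\zeta|\delta$ be the shortest initial segment of $z_\zeta$ that is not in $M[G]$. Then $0<\delta\le\zeta$. Let $\gamma$ be the stage treating its class.

We have $\gamma\notin M$. Otherwise $t$ could be assembled in $M[G]$ from one of its proper initial segments and a tail, or a translated last letter, of $u_\gamma$.

Nor does $\gamma$ treat the class of $y_\beta|\zeta$ for a branch stage $\beta\in M$. Otherwise, for some $\rho<\zeta$, the branch $(t|\rho)^\frown y_\beta[\rho,\omega_1)$ would contradict (7).

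By Proposition 3.2(c), there is a nonempty clopen $O$ with
$$\Phi_t\big[e_\delta^{-1}[O]\big]\subseteq N_\zeta.\tag{8}$$

Choose $q_0$ forcing all the above, with specific values of $\delta,\gamma,O$. Then $\gamma$ is free below $q_0$. We may also assume that $q_0$ decides an ordinal $\xi_0<\delta$ and a code for $t|\xi_0$, and forces the following.

- If $\delta$ is a limit, then $t[\xi_0,\delta)=u_\gamma[\xi_0,\delta)$.
- Otherwise $\delta=\xi_0+1$ and $t(\xi_0)=\lambda u_\gamma(\xi_0)$, for a specific $\lambda$.

Apply Lemma 5.1 with the following sets $D_\sigma$.

- If $\delta$ is a limit, choose $\xi\in[\xi_0,\delta)$ with $\sigma$ below $\xi$. Conditions in $D_\sigma$ decide a code for $u_\gamma[\xi_0,\xi)$. Put $U=L$.
- If $\delta$ is a successor, put $\xi=\xi_0$. Let $((\theta_n),\chi)$ be the chart chosen in $V[G_\gamma]$ at stage $\gamma$. Only finitely many $n$ satisfy $\chi(n,\emptyset)\in\operatorname{dom}\sigma$. Let $U$ be the complement of the union of the corresponding sets $\lambda\theta_nL$. Conditions in $D_\sigma$ decide the clopen set $U$.

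We obtain $q,\bar q,\sigma,\xi,U$, and $q$ decides a code in $M$ for $t|\xi$. Below $q$, the word $v=t[\xi,\delta)$ has a $P_\gamma$-name, and $v(\xi)\in U$. These choices ensure the following.

$(**)$ *Let $w\in V[G_\gamma]$ be a word starting at $\xi$, incomparable with $v$, with $w(\xi)\in U$. In $V[G_\gamma]$ one can compute $d\in Z_\delta\setminus\operatorname{dom}\sigma$ such that $\operatorname{pos}_v(z)=c_\gamma(d)$ for all $z\in[w]$.*

In the successor case, (3) gives $d=\chi(n,\emptyset)$, where $w(\xi)\in\lambda\theta_nL$. The definition of $U$ puts $d$ outside $\operatorname{dom}\sigma$.

In the limit case, let $\mu$ be the first position where $w$ and $v$ differ. By (3), $\operatorname{pos}_{v|(\mu+1)}$ has a constant value $a$ on $[w]$, of rank $\mu\ge\xi$. This value is computed in $V[G_\gamma]$, because $v|(\mu+1)$ is covered before $\gamma$. By (2), we can take $d=\psi_{\gamma,\mu+1}(a)$. Its rank puts it outside $\operatorname{dom}\sigma$.

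**Reflection.** Let $\gamma^*\le\omega_2$ be the least ordinal of $M$ above $\gamma$. In any generic extension containing $q$, let $\mathcal W$ be the set of nonempty words $w$ starting at $\xi$ such that:

- $w$ is covered before $\gamma^*$;
- $w(\xi)\in U$;
- $(t|\xi)^\frown w\subseteq z_\alpha$ for some $\alpha$.

Then $\mathcal W\in M[G]$ and $v\in\mathcal W$.

The set $\mathcal W$ is not a chain. Otherwise $(t|\xi)^\frown\bigcup\mathcal W$ would be an element of $M[G]$ extending $t$. If $\delta<\zeta$, this would put $t$ in $M[G]$. If $\delta=\zeta$, this element would have length $\omega_1$, contradicting (7).

Since $q$ and $\bar q$ are compatible, there are therefore $r\le\bar q$, countable ordinals $\alpha_0,\alpha_1$, and two codes with stages below $\gamma^*$, such that $r$ forces:

> The codes describe incomparable words $w_0,w_1$ starting at $\xi$, with $w_i(\xi)\in U$ and $(t|\xi)^\frown w_i\subseteq z_{\alpha_i}$.

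Here $t|\xi$ is referred to by its code, so all parameters lie in $M$. By elementarity, choose $r,\alpha_0,\alpha_1$ and the two codes in $M$. Then $\alpha_0,\alpha_1<\zeta$. The stages in the two codes lie in $M\cap\gamma^*\subseteq\gamma$, so these codes can be interpreted in $V[G_\gamma]$.

**The contradiction.** Obtain $q^+$ from $q$ by putting at coordinate $\gamma$ a name for the following piece. If one of the two codes describes a word $w$ satisfying the hypotheses of $(**)$, take the first such word and its point $d$. Use (E) to extend $\sigma$ so that it maps $d$ into $e_\delta^{-1}[O]$. Otherwise keep $\sigma$.

By Lemma 5.1, $q^+$ and $r$ are compatible. Work in a generic extension containing both. Neither $w_i$ extends $v$, because all initial segments of $w_i$ lie in $M[G]$ and $v$ does not. They cannot both be initial segments of $v$, because they are incomparable. So one of them is incomparable with $v$, and the first alternative in the definition of $q^+$ applies, say with $w=w_i$.

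By $(**)$, we have $\operatorname{pos}_v\big(z_{\alpha_i}[\xi,\omega_1)\big)\in e_\delta^{-1}[O]$. By (1) and (8),
$$z_{\alpha_i}\in\Phi_{t|\xi}\Phi_v\big[e_\delta^{-1}[O]\big]\subseteq N_\zeta.$$
This contradicts $\alpha_i<\zeta$. Hence $X$ is HS, and Theorem C is proved. ∎

## References

1. A. V. Arhangel'skii and J. van Mill, *Topological homogeneity*, in Recent Progress in General Topology III, Atlantis Press, 2014.
2. R. de la Vega, *Homogeneity properties in large compact S-spaces*, arXiv:math/0408339.
3. R. de la Vega, *A new bound on the cardinality of homogeneous compacta*, Topology Appl. 153 (2006).
4. R. de la Vega and K. Kunen, *A compact homogeneous S-space*, arXiv:math/0303239.
5. A. Dow, *An introduction to applications of elementary submodels to topology*, Topology Proc. 13 (1988).
6. A. Dow and E. Pearl, *Homogeneity in powers of zero-dimensional first-countable spaces*, Proc. Amer. Math. Soc. 125 (1997).
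7. V. V. Fedorchuk, *Fully closed mappings and the consistency of some theorems of general topology with the axioms of set theory*, Mat. Sb. 99 (1976).
8. T. Jech, *Set Theory*, 3rd ed., Springer, 2003.
9. P. Koszmider, *Forcing minimal extensions of Boolean algebras*, Trans. Amer. Math. Soc. 351 (1999).
10. K. Kunen, *Compact L-spaces and right topological groups*, Topology Proc. 24 (1999).
11. J. van Mill, *On the character and π-weight of homogeneous compacta*, Israel J. Math. 133 (2003).
12. E. Pearl (ed.), *Problems from Topology Proceedings*, arXiv:math/0312456.
13. E. Reznichenko, *Algebraic structures on the Cantor set*, arXiv:2207.01003.
14. S. Todorčević, *Partition Problems in Topology*, Contemp. Math. 84, Amer. Math. Soc., 1989.
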